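\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Plasmon zero-point energy of dense gases\\ of strongly interacting fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $N$ fermions on the unit torus in dimension $d\ge2$, with an interaction $N^{-\alpha}v$ of positive type, we determine the first correction to the elementary lower bound on the ground state energy. If $v$ is regular enough and $-1-\frac4d<\alpha<1-\frac2d$, it equals $N^{(1-\alpha)/2}\sum_k|k|\sqrt{\widehat v(k)/2}$ to leading order. This range of $\alpha$ is optimal. For $\widehat v(k)\sim|k|^{-s}$, $s>d+1$, $s\ne2d+2$, we find the exact range of $\alpha$, up to the endpoint, in which the random phase approximation is valid. We also prove matching upper and lower bounds in the thermodynamic limit, both for strong and for mean-field coupling.
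\end{abstract}

\section{Introduction}

The random phase approximation (RPA) \cite{BP53,GMB57,SBFB57} describes a dense Fermi gas by a family of harmonic oscillators for each Fourier mode of the density. Its rigorous justification has mostly been limited to a fixed volume and to couplings near the mean-field scaling. This paper concerns much stronger couplings, and infinite volume.

Let $d\ge2$, $\T^d=(\R/\Z)^d$ and $\Gamma=(2\pi\Z)^d$. Let $E_N$ be the lowest eigenvalue of
\[
H_N=\sum_{i=1}^N(-\Delta_i)+N^{-\alpha}\sum_{i<j}v(x_i-x_j)
\]
on antisymmetric functions. Throughout, $N=|\{p\in\Gamma:|p|\le k_F\}|$, and the real potential $v(x)=\sum_{k\in\Gamma}\widehat v(k)e^{ikx}$ satisfies
\begin{equation}\label{v}
\widehat v(k)=\widehat v(-k)\ge0\quad(k\ne0),\qquad \sum_k|k|\widehat v(k)<\infty .
\end{equation}
Positivity and the plane wave trial state give $0\le E_N-E_N^{(0)}\le CN^{1-\alpha-\frac1d}$, where
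\[
E_N^{(0)}=\sum_{|p|\le k_F}|p|^2+\frac{N^{2-\alpha}}2\widehat v(0)-\frac{N^{1-\alpha}}2v(0).
\]

For $d=3$, the plane wave bound is asymptotically exact at weak coupling \cite{HPR20}. At the mean-field value $\alpha=1-\frac2d$ the RPA was proved in \cite{BNPSS20,BNPSS21,BPSS23,CHN23} for $d=3$ and in \cite{CL26} for $d=2$. For strong coupling, $\alpha<1-\frac2d$, Fournais, Ruba and Solovej \cite{FRS} proved
\begin{equation}\label{FRS}
E_N-E_N^{(0)}=o(N^{1-\alpha-\frac1d}),
\end{equation}
which leaves the size of this difference undetermined. Christiansen, Hainzl and Nam \cite{CHN24} proved an RPA lower bound for $d=3$, $\frac{11}{36}<\alpha\le\frac13$ and radially decreasing $\widehat v$, including the Coulomb potential. They left the upper bound for $\alpha<\frac13$ open. In the thermodynamic limit, Benedikter, Lill, Porta and Schlein \cite{BLPS} recently proved the RPA upper bound for $d=3$, mean-field coupling and potentials with smooth, compactly supported Fourier transform.

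We replace \eqref{FRS} by an asymptotic equality. For regular $v$ the left hand side is the zero-point energy of the plasma oscillations, as the picture of Bohm and Pines \cite{BP53} suggests. A second critical exponent appears at $\alpha=-1-\frac4d$. There this energy reaches the size of the total kinetic energy, and the gas can lower it by becoming inhomogeneous. Our estimates also apply to large boxes. In particular they give the lower bound matching \cite{BLPS}.

We use two lower bounds. The first is a Bessel inequality for pair operators which is uniform in the volume. It comes from completing a square with operators cubic in the fermions, an idea we take from \cite{CHN24}. The second is based on the third-moment sum rule of Puff \cite{P65,MP68}, and remains valid when pairs no longer behave as bosons.

The main difficulty is the upper bound, because the density fluctuations must be reduced by a large power of $N$. We multiply the wave function by a Gaussian in the density modes, as in \cite{G61}, but we average over the center of the Gaussian and then move the particles so as to cancel it. This is a version of squeezing by measurement and feedback \cite{WM94}. Iterating it reduces the problem to a classical Markov chain. Modes of intermediate strength are treated beforehand by a Bogoliubov transformation. As in \cite{BLPS}, we give it a smooth kernel and estimate it in position space.

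\section{Statement of the main results}

\begin{thm}\label{main}
Let $-1-\frac4d<\alpha<1-\frac2d$ and $\Sigma=\sum_{k\neq0}|k|\sqrt{\widehat v(k)/2}\in[0,\infty]$. If $\Sigma=\infty$ or $\widehat v(k)=O(|k|^{-2d-2})$, then
\begin{equation}\label{plasmon}
\lim_{N\to\infty}\frac{E_N-E_N^{(0)}}{N^{(1-\alpha)/2}}=\Sigma .
\end{equation}
The lower limit is at least $\Sigma$ for every $v$ satisfying \eqref{v}. For $v=2a\cos(2\pi x^1)$ with $a$ large, \eqref{plasmon} is false for every $\alpha\le-1-\frac4d$.
\end{thm}

Thus \eqref{plasmon} holds for all $v\in C^{2d+2}$ satisfying \eqref{v}. It also holds, with no further decay assumption, whenever $\widehat v$ is radially decreasing.

To describe potentials with $\Sigma=\infty$ we need the full RPA. For an even, summable $w:\Gamma\setminus\{0\}\to[0,\infty)$ let $E(w)$ be the lowest eigenvalue of
\[
T+\frac12\sum_{k\ne0}w_k|\rho_k|^2,\qquad T=\sum_j(-\Delta_j)-\sum_{|p|\le k_F}|p|^2,\qquad\rho_k=\sum_je^{-ikx_j}.
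\]
Then $E(w)$ is increasing in $w$, and $E_N-E_N^{(0)}=E(N^{-\alpha}\widehat v)$. Let $C_k$ be the set of pairs $(p,h)\in\Gamma^2$ with $|p|>k_F\ge|h|$ and $p+h=k$. The energy of a pair is $\ve=|p|^2-|h|^2$. Define
\[
\cE(w)=\sum_{k\ne0}\cI_k,\qquad \cI_k=\frac1{2\pi}\int_0^\infty\log\Big(1+w_k\sum_{C_k}\frac{2\ve}{\ve^2+t^2}\Big)dt .
\]
This includes the exchange energy, which is often subtracted. With $\sigma$ the normalized measure on the unit sphere, the continuum counterpart of $\cI_k/(k_F|k|)$ is
\[
\cJ(g)=\frac1\pi\int_0^\infty\log\Big(1+\frac{dg}2\int\frac{\theta_1^2}{\theta_1^2+t^2}\,d\sigma(\theta)\Big)dt .
\]
It satisfies $\cJ(g)\le\sqrt{g/2}$, with ratio tending to $1$ as $g\to\infty$.

\begin{thm}\label{power}
Let $\alpha<1-\frac2d$. Suppose that $\widehat v(k)>0$ for $k\ne0$ and $|k|^s\widehat v(k)\to a>0$, where $s>d+1$ and $s\ne2d+2$. Put $\alpha_s=\min\{1-\frac{s+2}d,\,3-\frac{2s}d\}$.
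\begin{enumerate}
\item If $\alpha>\alpha_s$, then $E_N-E_N^{(0)}=(1+o(1))\cE(N^{-\alpha}\widehat v)$. This is asymptotic to $\Sigma N^{(1-\alpha)/2}$ if $s>2d+2$, and to
\[
k_F\Big(\frac{aN^{1-\alpha}}{k_F^2}\Big)^{\frac{d+1}s}\int_{\R^d}|q|\,\cJ(|q|^{-s})\frac{dq}{(2\pi)^d}\qquad\text{if }s<2d+2 .
\]
\item If $\alpha\le\alpha_s$, then $E_N-E_N^{(0)}=N^{2-\alpha-\frac sd+o(1)}$. For $\alpha<\alpha_s$ this exceeds $\cE(N^{-\alpha}\widehat v)$ by a power of $N$.
\end{enumerate}
\end{thm}

The next bound needs no regularity of the interaction.

\begin{thm}\label{lower}
For every $\epsilon>0$ there is $\delta>0$, depending only on $\epsilon$ and $d$, with the following property. If $N\ge1/\delta$ and $\cE(w)\le\delta N\min\{|k|,k_F\}^2$ for all $k$ in the support of $w$, then $E(w)\ge(1-\epsilon)\cE(w)$.
\end{thm}

In particular, $E_N-E_N^{(0)}\ge(1-o(1))\cE(N^{-\alpha}\widehat v)$ for all $\alpha>-\frac1d$ and all $v$ in \eqref{v}.

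Finally, let $V\neq0$ be real, even and continuous on $\R^d$, with
\[
|V(x)|\le C(1+|x|)^{-d-1},\qquad0\le\widehat V(k)=\int Ve^{-ikx}dx\le C(1+|k|)^{-s}.
\]
Let $e(\rho)$ be the ground state energy per volume, in the thermodynamic limit along Dirichlet cubes, of fermions at density $\rho$ with interaction $\rho^{-\alpha}V$. The limit exists because $V$ is stable and tempered \cite{R69}. Let $k_\rho$ be the Fermi momentum at density $\rho$, and put
\[
e^{(0)}=\tfrac d{d+2}\rho k_\rho^2+\tfrac12\rho^{2-\alpha}\widehat V(0)-\tfrac12\rho^{1-\alpha}V(0),\qquad
e_{\rm RPA}=k_\rho\int|k|\,\cJ\Big(\frac{\rho^{1-\alpha}\widehat V(k)}{k_\rho^2}\Big)\frac{dk}{(2\pi)^d}.
\]

\begin{thm}\label{TL}
Suppose that either {\rm(a)} $-1<\alpha<1-\frac2d$ and $s>2d+2$, or {\rm(b)} $\alpha=1-\frac2d$ and $s>d+1$. Then $e(\rho)=e^{(0)}+(1+o(1))e_{\rm RPA}$ as $\rho\to\infty$. In case {\rm(a)},
\[
e_{\rm RPA}=(1+o(1))\rho^{\frac{1-\alpha}2}\int|k|\sqrt{\widehat V(k)/2}\,\frac{dk}{(2\pi)^d}.
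\]
\end{thm}

An unscaled interaction, $\alpha=0$, is covered in every dimension $d\ge2$. The correction is then of order $\sqrt\rho$, while the elementary bounds recorded in \cite{FRS} differ by a term of order $\rho^{1-\frac1d}$.

We expect that $E(w)=(1+o(1))\cE(w)$ whenever $\cE(w)=o(Nk_F^2)$. We do not prove this in full. In particular, for slowly decaying $\widehat v$ with irregular behavior we obtain the sharp constant only in the lower bound.

\section{Proof}

\subsection{Preliminaries}

Write $\Lambda(r)=\{k\in\Gamma:0<|k|_\infty\le r\}$ and
\[
n_k=|C_k|,\qquad \omega_k=|k|\sqrt{2Nw_k},\qquad \mu_k=|k|(2k_F+|k|),\qquad g_k=Nw_k/k_F^2 .
\]
Let $a_p$ be the fermionic annihilation operators. Put $c_p=a_p$ for $|p|>k_F$, $c_p=a_{-p}^*$ for $|p|\le k_F$, and $e_p=||p|^2-k_F^2|$. On the $N$-particle space, $T=\sum e_pc_p^*c_p\ge0$. Let $\cN_I=\sum_{p\in I}c_p^*c_p$ and $\cN=\cN_\Gamma$, and let $\psi_0$ be the plane wave state.

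The number of lattice points in a ball of radius $r$ is $cr^d+o(r^{d-1})$. This gives
\begin{equation}\label{count}
n_k\asymp k_F^{d-1}\min\{|k|,k_F\},\qquad |\{p:e_p\le e\}|\le Ck_F^{d-2}e+o(k_F^{d-1})
\end{equation}
for $e=O(k_F^2)$; see \cite[Lemma 3]{FRS} for the first statement. We have $\cN\le T/e+|\{e_p\le e\}|$, so optimizing in $e$ gives
\begin{equation}\label{N}
\langle\cN\rangle\le Ck_F^{d-1}\sqrt{\langle T\rangle/N}+o(k_F^{d-1})\qquad\text{if }\langle T\rangle\le Nk_F^2 .
\end{equation}

Let $\Pi$ be the one-body projection on the Fermi ball. For a one-body operator $A$ put $\widetilde A=\dG(A)-\tr\Pi A$. This operator changes $\cN$ by at most $2$, and it obeys the standard bound
\begin{equation}\label{onebody}
\|\widetilde A\psi\|\le C\|A\|\,\|\cN\psi\|+C\|[A,\Pi]\|_\HS\|(\cN+1)^{1/2}\psi\| .
\end{equation}

On $C_k$ we have $0<\ve\le\mu_k$ and $\sum_{C_k}\ve=N|k|^2$. Using $\int_0^\infty\log(1+z^2/t^2)dt=\pi|z|$, we find
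\begin{equation}\label{I}
\tfrac12\Big(\sqrt{\mu_k^2+\omega_k^2}-\mu_k\Big)\le\cI_k\le\tfrac12\min\{w_kn_k,\omega_k\}.
\end{equation}
The two sides are comparable, because $n_k\asymp N|k|^2/\mu_k$.

Suppose that $|k|\to\infty$ and $|k|/k_F\to0$. Then sums over $C_k$ may be replaced by integrals, because the boundary layer has volume $O(k_F^{d-1})=o(n_k)$. For continuous $F$,
\begin{equation}\label{riemann}
\frac{k_F}{dN|k|}\sum_{C_k}F\Big(\frac{e_p}{2k_F|k|},\frac{e_h}{2k_F|k|}\Big)\to\int_{\theta_1>0}\int_0^{\theta_1}F(u,\theta_1-u)\,du\,d\sigma(\theta).
\end{equation}
If also $g_k\to g<\infty$, dominated convergence gives $\cI_k/(k_F|k|)\to\cJ(g)$.

\subsection{Lower bounds}

\begin{lem}\label{bessel}
Let $I,J_1,\dots,J_R\subset\Gamma$ be finite and disjoint. Let $b_{kj}=\sum c_hc_p$, summed over the $n_{kj}$ pairs $(p,h)\in I\times J_j$ with $p+h=k$. If $\beta_{kj}\ge0$ and $\beta_{kj}n_{kj}\le1$, then
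\[
Q:=\sum_{k,j}\beta_{kj}b_{kj}^*b_{kj}\le\cN_I+(R+1)\,\cN\sum_{k,j}|J_j|\beta_{kj}^2 .
\]
\end{lem}

\begin{proof}
For $p\in I$ and $h\in J_j$ put $Y_{ph}=\beta_{p+h,j}b_{p+h,j}$, and let $D_p=\sum_hc_h^*Y_{ph}$. Write $|X|^2=X^*X$. Since $Q=\sum_pc_p^*D_p$, positivity of $\sum_p|c_p-D_p|^2$ gives $2Q\le\cN_I+\sum_p|D_p|^2$. As $c_h$ commutes with all the $Y$,
\[
|D_p|^2=\sum_h|Y_{ph}|^2-\Big|\sum_hY_{ph}^*c_h\Big|^2+\sum_{h,h'}c_{h'}^*[Y_{ph'},Y_{ph}^*]c_h .
\]
The first term sums over $p$ to at most $Q$. We drop the second. It remains to bound the sum over $p$ of the third.

With $c_{q,S}=1_S(q)c_q$,
\[
[b_{k'j'},b_{kj}^*]=\delta_{kk'}\delta_{jj'}n_{kj}-\sum_{r\in I}c^*_{k-r,J_j}c_{k'-r,J_{j'}}-\delta_{jj'}\sum_{r\in J_j}c^*_{k-r,I}c_{k'-r,I}.
\]
Define
\[
X^j_{pr}=\sum_k\beta_{kj}c^*_{k-r,J_j}c_{k-p,J_j},\qquad \bar X^j_{pr}=\sum_k\beta_{kj}c^*_{k-r,I}c_{k-p,J_j}.
\]
Normal ordering shows that the first two terms of the commutator contribute exactly $\sum_{p,r\in I}|\sum_jX^j_{pr}|^2$. The last term contributes at most $\sum_j\sum_{p\in I,r\in J_j}|\bar X^j_{pr}|^2$.

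Let $c_j(x)=\sum_{h\in J_j}e^{ihx}c_h$, so that $\|c_j(x)\|^2=|J_j|$ and $\int|c_j(x)|^2dx\le\cN$. Let $\check\beta_j(x)=\sum_k\beta_{kj}e^{ikx}$. Extending the sums to $\Gamma$ and using Parseval's identity,
\[
\sum_{p,r}|X^j_{pr}|^2=\iint|\check\beta_j(y-x)|^2\,|c_j^*(y)c_j(x)|^2dx\,dy\le|J_j|\,\cN\sum_k\beta_{kj}^2 .
\]
For fixed $r$, Parseval's identity in $p$ gives
\[
\sum_p|\bar X^j_{pr}|^2=\int\Big|\Big(\sum_k\beta_{kj}e^{-ikx}c^*_{k-r,I}\Big)c_j(x)\Big|^2dx\le\cN\sum_k\beta_{kj}^2 .
\]
Summing over $r\in J_j$ and $j$, with the Cauchy--Schwarz inequality for $\sum_jX^j_{pr}$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
By monotonicity we may assume that $w$ has finite support. Let $\psi$ be a ground state. We may assume $E(w)\le\cE(w)$. Then \eqref{N} shows that $\tau=\max_{w_k>0}\langle\cN\rangle/n_k$ is at most $C\sqrt\delta+o(1)$.

Fix a small $\gamma>0$. Divide the momenta outside the Fermi ball into shells $I$ on which $e_I\le e_p<(1+\gamma)e_I$, with $e_I\in(1+\gamma)^\Z$. Divide those inside into shells $J$ in the same way. For $a=(I,J)$ let $b_{ka}$ and $n_{ka}$ be as in Lemma \ref{bessel}. With $\mu_k'=\min\{\mu_k,k_F^2\}$, we retain $a$ for the mode $k$ if
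\[
\gamma\mu_k\le e_I\le\mu_k,\qquad\gamma\mu_k'\le e_J\le\mu_k',\qquad n_{ka}\ge\gamma^4n_k .
\]
By \eqref{count}, at most $C\gamma n_k$ pairs of $C_k$ are discarded. (For $|k|>4k_F$ every pair has $e_p\ge\mu_k/3$.) Retained shells satisfy $|J|\le Cn_k$, and also $|I|\le C_\gamma n_k$ if $|k|\le k_F/\gamma$.

Put $\ve_{ka}=e_I+e_J$ if $|k|\le k_F/\gamma$, and $\ve_{ka}=e_I$ otherwise. Then $\ve_{ka}\le\ve\le(1+C\gamma)\ve_{ka}$ for the pairs in $a$. Let $\theta_k=\min\{1,w_kn_k/(\gamma^2\mu_k)\}$. By \eqref{I},
\begin{equation}\label{theta}
\theta_k\mu_k+\sqrt{\theta_k\mu_kw_kn_k}\le C_\gamma\cI_k .
\end{equation}

Apply Lemma \ref{bessel} with $\beta=\theta_k/n_{ka}$ to each shell $I$ and its retained partners $J$. Apply it also to each shell $J$ and its partners $I$, using only the modes $|k|\le k_F/\gamma$. Each shell has at most $C_\gamma$ partners. Multiplying by $e_I$, respectively $e_J$, and summing gives
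\begin{equation}\label{kin}
\langle T\rangle\ge\sum_{k,a}\frac{\theta_k\ve_{ka}}{n_{ka}}\|b_{ka}\psi\|^2-C_\gamma\tau\,\cE(w).
\end{equation}

Now fix $k$ and write $\lambda_a=\theta_k\ve_{ka}$. Let $A_i$ run through the operators
\[
\sqrt{\lambda_a/n_{ka}}\;b_{ka},\qquad\sqrt{\lambda_a/n_{ka}}\;b^*_{-k,a},\qquad\sqrt{w_k}\,\rho_k .
\]
The matrix $S_{ij}=\langle[A_i^*,A_j]\rangle$ is a difference of two Gram matrices. Hence its trace norm is at most $\sum_i(\|A_i\psi\|^2+\|A_i^*\psi\|^2)$. Since $[b_{ka},b_{ka}^*]\le n_{ka}$, it follows that
\begin{equation}\label{unc}
\sum_{\pm,a}\frac{\lambda_a}{n_{ka}}\|b_{\pm k,a}\psi\|^2+w_k\|\rho_k\psi\|^2\ge\frac12\|S\|_1-\sum_a\lambda_a .
\end{equation}
Each $A_i$ has the form $\sum_pf_i(p)a^*_{p-k}a_p$, so $S_{ij}=\sum_pf_i(p)f_j(p)\langle a_p^*a_p-a_{p-k}^*a_{p-k}\rangle$. By \eqref{theta}, $S$ differs by at most $C_\gamma\tau\cI_k$ in trace norm from its value in the state $\psi_0$, which is
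\[
S^0=\begin{pmatrix}-\lambda&0&-u\\0&\lambda&u\\-u^T&u^T&0\end{pmatrix},\qquad\lambda=\mathrm{diag}(\lambda_a),\quad u_a=\sqrt{w_k\lambda_an_{ka}} .
\]
We have $\|S^0\|_1=\frac1\pi\int_0^\infty\log\det(1+(S^0)^2/t^2)dt$ and
\[
|\det(S^0-it)|=t\prod_a(\lambda_a^2+t^2)\Big(1+\sum_a\frac{2u_a^2}{\lambda_a^2+t^2}\Big).
\]
Therefore the right hand side of \eqref{unc} is at least $2\cI_k'-C_\gamma\tau\cI_k$, where
\[
\cI_k'=\frac{\theta_k}{2\pi}\int_0^\infty\log\Big(1+\frac{w_k}{\theta_k}\sum_a\frac{2\ve_{ka}n_{ka}}{\ve_{ka}^2+t^2}\Big)dt .
\]

If $\theta_k<1$, the logarithm is $\log(1+x)$ with $x\le2\gamma$. Thus $\cI_k'\ge(1-C\gamma)w_kn_k/2\ge(1-C\gamma)\cI_k$. If $\theta_k=1$, we use that $\log(1+x)$ is concave and subadditive. Rounding the energies costs a factor $1-C\gamma$. The discarded pairs contribute at most $C\min\{\gamma w_kn_k,\sqrt{\gamma w_kn_k\mu_k}\}\le C\sqrt\gamma\,\cI_k$.

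Summing \eqref{unc} over the pairs $\{k,-k\}$ and using \eqref{kin} gives $E(w)\ge(1-C\sqrt\gamma-C_\gamma\tau)\cE(w)$. Choose first $\gamma$ and then $\delta$.
\end{proof}

\begin{lem}\label{sumrule}
Let $\alpha<1-\frac2d$. If $\alpha>-1-\frac4d$, or if $\widehat v(k)>0$ for all $k\ne0$, then $\liminf N^{-(1-\alpha)/2}(E_N-E_N^{(0)})\ge\Sigma$.
\end{lem}

\begin{proof}
Put $\lambda=N^{-\alpha}$. Passing to a subsequence, we may assume $E_N-E_N^{(0)}\le C\sqrt{\lambda N}$. Take a finite symmetric set $\Lambda\not\ni0$ on which $\widehat v>0$. Let $w=\lambda\widehat v1_\Lambda$ and $U=\frac12\sum w_q|\rho_q|^2$. For $0<\tau\le1$ let $\psi$ be a ground state of $H=T+\tau U$. It is smooth.

Suppose first that $\alpha>-1-\frac4d$. Then $\langle T\rangle=o(Nk_F^2)$. By \eqref{N}, \eqref{onebody} and $\cN\le2N$,
\begin{equation}\label{lln}
\|\rho_q\psi\|=o(N)\quad\text{for each fixed }q\ne0 .
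\end{equation}
Let $k\in\Lambda$, let $f(x)$ be $\cos kx$ or $\sin kx$, and put
\[
F=\sum_jf(x_j),\qquad m_i=\langle F\psi,(H-E(\tau w))^iF\psi\rangle .
\]
Then $m_1=\langle\sum_j|\nabla f(x_j)|^2\rangle=(\frac12+o(1))N|k|^2$. With $D=[H,F]$ we have $m_3=\frac12\langle[D,[D,H]]\rangle$.

The kinetic part of this double commutator is a one-body differential operator of second order. Its expectation is $O(Nk_F^2+\langle T\rangle)=o(\lambda N^2)$. With $\partial=\sum_j\nabla f(x_j)\cdot\nabla_j$, the potential part of $m_3$ is
\[
2\tau\langle\partial^2U\rangle=2\tau\sum_qw_q\big\langle|\partial\rho_q|^2+\mathrm{Re}\,\bar\rho_q\,\partial^2\rho_q\big\rangle .
\]
Here $|\partial^2\rho_q|\le CN$ and $|\partial\rho_q|=\frac12|k\cdot q|\,|\rho_{q-k}\mp\rho_{q+k}|$. By \eqref{lln} only $q=\pm k$ contribute, and $m_3=(1+o(1))\tau\omega_k^2m_1$. H\"older's inequality gives $m_0\ge m_1^{3/2}m_3^{-1/2}$. Adding the results for the cosine and the sine,
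\[
\|\rho_k\psi\|^2\ge(1-o(1))\frac{N|k|^2}{\sqrt\tau\,\omega_k}.
\]
The concave function $E(\tau w)$ has derivative $\langle U\rangle$ for almost every $\tau$. Fatou's lemma gives $E(w)\ge(1-o(1))\frac12\sum_\Lambda\omega_k$. Now enlarge $\Lambda$.

If $\widehat v>0$ and $\alpha$ is arbitrary, keep also the couplings $\delta\lambda\widehat v(q)$ for nonzero $q\in(\Lambda+\Lambda)\setminus\Lambda$. The bound on the potential energy then gives \eqref{lln} for all the $q$ used above. The extra modes add at most $C\delta\lambda N^2$ to $m_3$. Let $\delta\to0$ at the end.
\end{proof}

\subsection{Measurement and feedback}

We use two operations on wave functions. For the first, take a finite symmetric set of modes and frequencies $\Omega(k)=\Omega(-k)>0$. For complex numbers $y_k=\bar y_{-k}$, multiply $\psi$ by
\[
\Theta_y=\prod_{\{k,-k\}}(\pi\sigma_k^2)^{-1/2}\exp\Big(-\frac{|\rho_k-y_k|^2}{2\sigma_k^2}\Big),\qquad\sigma_k^2=\frac{N|k|^2}{\Omega(k)} .
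\]
Since $\int\Theta_y^2dy=1$, the family $\Theta_y\psi$ defines a mixed state with the same distribution of positions. The outcome $y_k$ equals $\rho_k$ plus an independent Gaussian of variance $\sigma_k^2$. From $\int\Theta_y\nabla\Theta_y\,dy=0$ and $|\nabla\rho_k|^2=N|k|^2$ we get
\begin{equation}\label{measure}
\int\langle\Theta_y\psi,T\Theta_y\psi\rangle dy=\langle\psi,T\psi\rangle+\frac14\sum_k\Omega(k)\,\|\psi\|^2 .
\end{equation}
The second operation is the unitary $U_\xi$ which moves every particle by the diffeomorphism $x\mapsto x+\xi(x)$.

\begin{lem}\label{move}
Let $0<\gamma\le1$. Let $\xi$ be a real vector field with spectrum in $\Lambda(K)$, where $K\le k_F$, and suppose $K\|\xi\|_\infty\le c_d\gamma$ with $c_d$ small. Then
\[
U_\xi^*TU_\xi\le(1+2\gamma)T+C\gamma^{-1}Nk_F^2K^2\|\xi\|_2^2 .
\]
\end{lem}

\begin{proof}
For normalized $\psi$ let $f(t)=\langle U_{t\xi}\psi,TU_{t\xi}\psi\rangle\ge0$, where $|t|\le1/\gamma$. Up to an additive constant,
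\[
f(t)=\sum_j\int\big|(1+tD\xi(x_j))^{-T}\big(\nabla_j\psi-\tfrac12\psi\,\nabla\log\det(1+tD\xi)(x_j)\big)\big|^2 .
\]
Since $|t|\,\|D\xi\|_\infty\le\frac12$, differentiation gives
\[
|f''|\le C\sum_j\int\big(|D\xi(x_j)|^2|\nabla_j\psi|^2+|D^2\xi(x_j)|^2|\psi|^2\big).
\]
Split the momentum of particle $j$ at $2k_F$. For low momenta use that the one-body density matrix is at most $1$. For high momenta use $\sum_{|p|>2k_F}|p|^2a_p^*a_p\le\frac43T$. With Bernstein's inequality,
\[
|f''|\le CNk_F^2K^2\|\xi\|_2^2+CK^2\|\xi\|_\infty^2f(0).
\]
Taylor's formula and $f(-1/\gamma)\ge0$ give $f(1)\le(1+\gamma)f(0)+\gamma^{-1}\sup|f''|$.
\end{proof}

In the rest of this subsection $N\to\infty$, and $w,\kappa,K,\psi$ may depend on $N$. We assume that
\begin{equation}\label{W}
g_k\le C(\kappa/|k|)^s,\qquad1\le\kappa\le N^C,\qquad2\pi\le K\le k_F^{1-c},
\end{equation}
with fixed $s>d+1$ and $0<c<1$. Put
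\[
\zeta=k_F^{-c(s-d-1)/(2s)},\qquad K'=\zeta k_F\gg K .
\]

Let $Q_r$ be the Fourier projection on $\Lambda(r)$. We use that $Q_r$ and the projection on gradient fields are bounded on $L^p$, $1<p<\infty$, uniformly in $r$. We also use Nikolskii's inequality $\|Q_rf\|_\infty\le Cr^{d/p}\|Q_rf\|_p$. To a configuration we associate the measure $\nu=N^{-1}\sum_j\delta_{x_j}$ and the field
\[
P(x)=\sum_{k\ne0}\frac{-ik}{N|k|^2}\rho_ke^{ikx},\qquad\operatorname{div}P=\nu-1 .
\]
Note that $\frac12w_k|\rho_k|^2=\frac N4\omega_k^2|\widehat P(k)|^2$. We call a normalized state $\psi$ \emph{admissible} if:
\begin{itemize}
\item[(A1)] its pair density is at most $CN^2$;
\item[(A2)] $\sum_{\Lambda(K)}|k|^{-2}\|\rho_k\psi\|^2\le C_0(k_FK)^{d-1}$, with a constant $C_0$ depending only on $d$;
\item[(A3)] the event $K'\|Q_{2K'}P\|_\infty>\zeta^{5/4}$ has probability $O(N^{-j})$ for every $j$.
\end{itemize}

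Here is a criterion for (A3). For $\phi\in C_c^\infty(\R^d\setminus\{0\})$ let $A_{r,x}$ be multiplication by the function $z\mapsto r^{-d}\sum_k\phi(k/r)e^{ik(x-z)}$. It suffices that, for all $\phi$ and $j$, and uniformly in $x$ and $1\le r\le 8dK'$,
\begin{equation}\label{crit}
\|(\widetilde A_{r,x})^j\psi\|^{1/j}\le C_{j,\phi}\,r^{1-d}(k_FK')^{(d-1)/2}.
\end{equation}
Indeed, the smooth dyadic pieces of $P(x)$ have the form $N^{-1}r^{d-1}\widetilde A_{r,x}$. Hence $(\E\|K'Q_{2K'}P\|_p^p)^{1/p}\le C_p\zeta^{3/2}\log N$ for all $p$. The inequalities of Nikolskii and Markov then give (A3).

By \eqref{count},
\begin{equation}\label{vac}
\|A_{r,x}\|+\|[A_{r,x},\Pi]\|_\HS\le C(k_F/r)^{(d-1)/2}.
\end{equation}
So \eqref{onebody} implies \eqref{crit} for $\psi_0$. Since also $\|\rho_k\psi_0\|^2=n_k$, the state $\psi_0$ is admissible.

\begin{prop}\label{feedback}
Assume \eqref{W}, let $\psi$ be admissible, and fix $0<\gamma<1$. Then
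\begin{align*}
E(w)\le{}&(1+\gamma)\Big[\langle\psi,T\psi\rangle+\frac12\sum_{\Lambda(K)}\omega_k+\frac12\sum_{\Lambda(K')\setminus\Lambda(K)}w_k\|\rho_k\psi\|^2\Big]\\
&+C_\gamma k_FK^{d+1}+o\big(k_F\kappa^{s/2}+k_F\kappa^sK^{d+1-s}\big),
\end{align*}
where $C_\gamma$ depends only on $d$ and $\gamma$. The bound is attained by a mixed state in which the expected number of pairs at distance at most $r$ is at most $CN^2r^d$, for all $r$.
\end{prop}

\begin{proof}
We prove the bound with $1+C\gamma$ in place of $1+\gamma$, which is equivalent.

\emph{The trial state.} Let $\Omega_\ell=2^\ell k_FK$ and $K_0=K$. For $\ell\ge1$ let
\[
K_\ell=\max\{|k|_\infty:k\in\Lambda(K),\ \omega_k>\Omega_{\ell-1}/\zeta\},
\]
with $K_\ell=0$ if the set is empty. Only $O(\log N)$ of these numbers are nonzero. On $\mathcal A_\ell=\Lambda(K_\ell)\setminus\Lambda(K_{\ell+1})$ we have $\omega_k\le\Omega_\ell/\zeta$. Moreover, by \eqref{W},
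\begin{align}
B:=\sum_\ell\Omega_\ell K_\ell^d&\le k_FK^{d+1}+C\zeta\log N\max_{\Lambda(K)}|k|^d\omega_k\notag\\
&\le2k_FK^{d+1}+o\big(k_F\kappa^{s/2}+k_F\kappa^sK^{d+1-s}\big).\label{B}
\end{align}

At step $\ell=0,1,\dots$ we measure the modes in $\Lambda(K_\ell)$. We take $\Omega(k)=\max\{\Omega_\ell,\omega_k\}$ on $\mathcal A_\ell$ and $\Omega(k)=\Omega_\ell$ on the other modes. The outcome determines the field
\[
\xi_\ell=Q_{K_\ell}P_\ell+\Xi_\ell .
\]
Here $P_\ell$ is the field of the current configuration, and $\Xi_\ell$ is Gaussian noise with $\E|\widehat\Xi_\ell(k)|^2=(N\Omega(k))^{-1}$. If $K'\|\xi_\ell\|_\infty\le2^{-\ell/2}\zeta$ we apply $U_{\xi_\ell}$. Otherwise we do nothing.

Averaging over all outcomes gives a fermionic mixed state. The joint law of positions and outcomes is that of the classical process just described, started from $|\psi|^2$. The composed displacement is always bi-Lipschitz with constant $2$. So (A1) gives the assertion about pairs.

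\emph{Contraction.} Call an outcome good if $K'\|Q_{2K'}P_0\|_\infty\le\zeta^{5/4}$ and $K'\|\Xi_\ell\|_\infty\le2^{-\ell/2}\zeta^{5/4}$ for all $\ell$. The variance of $K'\Xi_\ell(x)$ is at most $C2^{-\ell}\zeta^{d+1}$. By (A3) and Gaussian tails, the bad event has probability $O(N^{-j})$ for every $j$. Its contribution to the potential energy, and to the last term in Lemma \ref{move}, is therefore $o(1)$. From now on we work on the good event.

Let $f$ denote a trigonometric polynomial with frequencies $|k|_\infty\le2K'$, and let $f^\sharp(x)=\sup_{|y|\le1/K'}|f(x+y)|$. Call $\nu$ \emph{$\tau$-uniform} if $|\int f(d\nu-dx)|\le\tau\|f\|_1$ for all such $f$. If $\tau\le1$, testing with a Fej\'er kernel shows that balls of radius $1/K'$ have mass at most $CK'^{-d}$. Writing $f$ as its convolution with a rapidly decaying kernel at scale $1/K'$, we obtain
\begin{equation}\label{MZ}
\|f^\sharp\|_{L^p(\nu)}\le C\|f\|_p,\qquad1\le p<\infty .
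\end{equation}
Consequently, moving each point by at most $D\le1/K'$ increases $\tau$ by at most $CK'D$. The initial measure is $C\zeta^{5/4}$-uniform, by Bernstein's inequality.

We show by induction that $K'\|\xi_\ell\|_\infty\le2^{-\ell/2}\zeta^{9/8}$, so that the feedback is always applied. Suppose this holds up to step $\ell$. Then $\nu_\ell$ is $C\zeta^{9/8}$-uniform. Define $R_\ell$ by
\[
Q_{K'}P_{\ell+1}=Q_{K'}P_\ell-\xi_\ell-R_\ell .
\]
For $f$ with spectrum in $\Lambda(K')$,
\[
\int\nabla f\cdot R_\ell=\int\big[f(x+\xi_\ell)-f(x)-\xi_\ell\cdot\nabla f\big]d\nu_\ell+\int\xi_\ell\cdot\nabla f\,(d\nu_\ell-dx).
\]
By Taylor's formula, \eqref{MZ} and uniformity, this is at most $C\zeta^{9/8}\|\xi_\ell\|_p\|\nabla f\|_{p'}$ in absolute value. Since $R_\ell$ is a gradient, duality gives
\begin{equation}\label{R}
\|R_\ell\|_p\le\zeta\|\xi_\ell\|_p
\end{equation}
for each fixed $1<p<\infty$ and large $N$. On the other hand,
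\begin{equation}\label{rec}
Q_{K_\ell}P_{\ell+1}=-\Xi_\ell-Q_{K_\ell}R_\ell,\qquad\xi_{\ell+1}=\Xi_{\ell+1}-Q_{K_{\ell+1}}(\Xi_\ell+R_\ell).
\end{equation}
These relations propagate the bound $K'\|\xi_\ell\|_p\le C_p2^{-\ell/2}\zeta^{5/4}$, which holds for $\ell=0$. Nikolskii's inequality with a large fixed $p$ closes the induction.

Let $z_\ell^2=K_\ell^d/(N\Omega_\ell)$, and let $u_\ell^2$ be the expectation of $\|\xi_\ell\|_2^2$ over the good event. By (A2), \eqref{R} and \eqref{rec}, we have $u_0\le Cz_0$ and $u_{\ell+1}\le C(z_\ell+z_{\ell+1})+\zeta u_\ell$. Therefore
\begin{equation}\label{u}
\sum_\ell u_\ell\le Cz_0,\qquad N\sum_\ell\Omega_\ell^2\Big(\sum_{j\ge\ell}u_j\Big)^2\le CN\sum_\ell\Omega_\ell^2u_\ell^2\le CB .
\end{equation}

\emph{Energy.} By \eqref{measure}, the measurements cost at most $\frac14\sum_{\Lambda(K)}\omega_k+CB$. Apply Lemma \ref{move} at step $\ell$ with parameter $2^{-\ell/2}\gamma$. By \eqref{u}, the final kinetic energy is at most
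\[
(1+C\gamma)\Big(\langle\psi,T\psi\rangle+\frac14\sum_{\Lambda(K)}\omega_k\Big)+C_\gamma B .
\]

On $\mathcal A_\ell$ the final field has the Fourier coefficients of $-\Xi_\ell-\sum_{j\ge\ell}R_j$. By \eqref{R}, \eqref{u} and $\omega_k\le\Omega_\ell/\zeta$, the potential energy of the modes in $\Lambda(K)$ is at most $\frac{1+\gamma}4\sum_{\Lambda(K)}\omega_k+C_\gamma B$.

On $\Lambda(K')\setminus\Lambda(K)$ the final field is $P_0-\sum_jR_j$. These modes contribute $1+\gamma$ times their initial potential energy, plus at most
\[
C_\gamma N\zeta^2z_0^2\max_{k\notin\Lambda(K)}\omega_k^2\le C\zeta^2k_F\kappa^sK^{d+1-s}.
\]

For the remaining modes, apply Parseval's identity to $\sum_j1_{\{|x-x_j|\le c/r\}}$. It shows that $\sum_{\Lambda(r)}|\rho_k|^2$ is at most $Cr^d$ times the number of pairs $(i,j)$, including $i=j$, at distance at most $1/r$. Its expectation is thus at most $C(Nr^d+N^2)$. Summing over dyadic $r\ge K'$ bounds the energy of these modes by
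\[
Ck_F^{d+2}(\kappa/K')^s\le C\zeta^sk_F\kappa^sK^{d+1-s},
\]
by the choice of $\zeta$. Together with \eqref{B} this proves the proposition.
\end{proof}

Taking $\psi=\psi_0$ we obtain
\begin{equation}\label{U0}
E(w)\le\frac{1+\gamma}2\sum_{\Lambda(K)}\omega_k+\sum_{k\notin\Lambda(K)}w_kn_k+C_\gamma k_FK^{d+1}+o\big(k_F\kappa^{s/2}+k_F\kappa^sK^{d+1-s}\big).
\end{equation}
By \eqref{count} and \eqref{W}, the second sum is at most $Ck_F\kappa^sK^{d+1-s}$.

\subsection{Modes of intermediate strength}

\begin{prop}\label{bog}
Suppose that $g_k\le C(\kappa/|k|)^s$ with $d+1<s<2d+2$, and that $\kappa\to\infty$ and $\kappa/k_F\to0$. Suppose also that $g_k-G(k/\kappa)\to0$ locally uniformly in $k/\kappa\in\R^d\setminus\{0\}$, where $G$ is continuous on that set. Then
\[
\cE(w)=k_F\kappa^{d+1}\Big(\int|q|\cJ(G(q))\frac{dq}{(2\pi)^d}+o(1)\Big),\qquad E(w)\ge\cE(w)-o(k_F\kappa^{d+1}).
\]
If $\kappa\le k_F^{1-c}$ for some $c>0$, then also $E(w)\le\cE(w)+o(k_F\kappa^{d+1})$.
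\end{prop}

\begin{proof}
Let $\mathcal D=\{q:\delta<|q|_\infty<1/\delta\}$ and $K=\delta\kappa$. We have
\begin{equation}\label{tails}
\sum_{\Lambda(K)}\omega_k+\sum_{|k|_\infty\ge\kappa/\delta}w_kn_k\le C(\delta^{d+1-s/2}+\delta^{s-d-1})k_F\kappa^{d+1}.
\end{equation}
The formula for $\cE(w)$ follows from this, \eqref{I} and \eqref{riemann}. The lower bound follows from Theorem \ref{lower} applied to $w1_{\kappa\mathcal D}$, because $k_F\kappa^{d+1}=o(N\kappa^2)$. For the upper bound we construct a suitable admissible state.

\emph{Step 1: the kernel.} Put $n=k_F^{d-1}\kappa$ and $\eta=(\kappa^d/n)^{1/2}\to0$. A \emph{symbol} is a function
\[
f(p,h)=F(e_p/k_F\kappa)\,F'(e_h/k_F\kappa),\qquad F,F'\in C_c^\infty(0,\infty)\text{ real}.
\]
For real $f\in\ell^2(C_k)$ let $b_k(f)=\sum_{C_k}f\,c_hc_p$. We identify $C_{-k}$ with $C_k$ by reflection. Given finitely many symbols $f_a$ and a real symmetric matrix $m(q)$, define on $\ell^2(C_k)$
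\[
M_k=\frac1n\sum_{a,a'}m_{aa'}(k/\kappa)|f_a\rangle\langle f_{a'}|,\qquad
\mathcal F_k=\tr(\ve\sinh^2M_k)+\frac{w_k}2\langle1,e^{2M_k}1\rangle .
\]
We claim that for any $\gamma>0$ we can choose the $f_a$ and an even $m\in C_c^\infty(\mathcal D)$, independent of $N$, such that for large $N$
\begin{equation}\label{opt}
\sum_{k\in\kappa\mathcal D}\mathcal F_k\le\sum_{k\in\kappa\mathcal D}\cI_k+\gamma k_F\kappa^{d+1}.
\end{equation}

Choose symbols $0\le f_a\le1$ with disjoint supports, on each of which $\ve$ varies by a factor at most $1+\gamma'$. By \eqref{riemann} we can arrange $\sum_{C_k}(1-\sum_af_a^2)\le\gamma'n$ for $k\in\kappa\mathcal D$. On the span of the $f_a$, the operator $\ve$ compresses to a diagonal matrix $\bar\ve$, and the vector $1$ projects to a vector $u$. We have $\|f_a\|^2\le u_a^2\le|C_k\cap\operatorname{supp}f_a|$. With $X=e^{2M_k}$ restricted to this span,
\[
\mathcal F_k=\tfrac14\tr\big[(\bar\ve+2w_kuu^T)X+\bar\ve X^{-1}-2\bar\ve\big]+\tfrac12w_k(n_k-|u|^2).
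\]
The last term is at most $\gamma'w_kn$. The minimum of the first over $X>0$ is
\[
\tfrac12\tr\big[(\bar\ve^2+2w_k\bar\ve^{1/2}uu^T\bar\ve^{1/2})^{1/2}-\bar\ve\big]=\frac1{2\pi}\int_0^\infty\log\Big(1+\sum_a\frac{2w_k\bar\ve_au_a^2}{\bar\ve_a^2+t^2}\Big)dt\le(1+\gamma')\cI_k .
\]
By \eqref{riemann}, $\mathcal F_k/(k_F\kappa)$ converges locally uniformly to a continuous function of $q=k/\kappa$ and $m$. The minimization just made applies to this limit at each $q$, after omitting the $f_a$ whose normalized limiting norm vanishes. By compactness a piecewise constant $m$ is almost optimal on $\mathcal D$. Smoothing it and cutting it off gives \eqref{opt}.

Now define
\[
\cG=\frac1{2n}\sum_{k,a,a'}m_{aa'}(k/\kappa)\,b_k^*(f_a)b_{-k}^*(f_{a'})-\text{h.c.},\qquad\psi_t=e^{t\cG}\psi_0\quad(0\le t\le1).
\]
Constants in Steps 2--4 may depend on $\delta$, the $f_a$ and $m$.

\emph{Step 2: localization.} For a symbol $f$ and $\phi\in C_c^\infty(\R^d\setminus\{0\})$,
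\[
(n\kappa^d)^{-1/2}\sum_k\phi(k/\kappa)e^{iky}b_k(f)=\dG(Z_y),\qquad Z_y=\eta\,\mathsf F'A_{\kappa,y}\mathsf F .
\]
Here $\mathsf F$ and $\mathsf F'$ are the Fourier multipliers given by $F$ outside and $F'$ inside the Fermi ball. We use the letter $Z$ also for the adjoints of such operators. Then $\cG$ is a finite sum of terms $\pm\frac12\kappa^d\int\dG(Z_y)\dG(Z'_y)dy$, and $\dG(Z_y)=\widetilde Z_y$.

Let $W_y(x)=1+\kappa^2\sum_i|e^{2\pi ix^i}-e^{2\pi iy^i}|^2\asymp1+\kappa^2\dist(x,y)^2$. Finite differences of order $j$ of the multipliers are $O(\kappa^{-j})$ and are supported on $O(n)$ momenta. Commute the factors of $W_y$ through them. This shows that $W_y^jZ_yW_y^j$ is a finite sum of terms $\eta\mathsf F_1u\mathsf F_2$, where $|u|\le CW_y^{-d}$ and the $\mathsf F_i$ are bounded multipliers supported on $O(n)$ momenta. Hence, for every $j$ and every function $A$,
\begin{equation}\label{Z}
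\|W_y^jZ_yW_y^j\|\le C\eta,\qquad\|W_y^jZ_yW_y^j\|_1\le\frac C\eta,\qquad\|AW_y^jZ_y\|_1\le C\sqrt n\,\|A\|_{L^2}.
\end{equation}
In particular $\|W_y^jZ_yW_y^j\|_\HS\le C$.

For a one-body operator $A$, with maxima taken over the $Z$ occurring in $\cG$, put
\begin{align*}
|A|_*&=\|A\|+\|[A,\Pi]\|_\HS+\kappa^d\int\max\|[A,Z_y]\|_1dy,\\
|A|_{**}&=\kappa^d\int\max|[A,Z_y]|_*dy .
\end{align*}
We claim that, for $1\le r\le k_F$ and $\bar r=\max\{r,\kappa\}$,
\begin{equation}\label{norms}
|Z_x|_*\le C,\quad|Z_x|_{**}\le C\eta,\quad|A_{r,x}|_*\le Cr^{1-d}(k_F\bar r)^{\frac{d-1}2},\quad|A_{r,x}|_{**}\le Cr^{1-d}\bar r^{d-1}.
\end{equation}

Fix a large $j$ and note that $\|W_y^{-j}W_z^{-j}\|_\infty\le CW_y(z)^{-j}$. By \eqref{Z}, an operator $A'$ with $\|W_y^jA'W_y^j\|\le\eta\sigma$ and $\|A'\|_\HS\le\sigma$ satisfies $|A'|_*\le C\sigma$. This applies to $Z_y$ with $\sigma=C$. It applies to $[Z_x,Z_y]$ with $\sigma=C\eta W_x(y)^{-j}$. This proves the first two bounds.

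For $A=A_{r,x}$ it applies to $[A,Z_y]=[A-A(y),Z_y]$ with $\sigma=C\sigma_y$, where $\sigma_y=\|(A-A(y))W_y^{-j}\|_\infty$. The decay of $A$ and of its gradient gives
\[
\sigma_y\le\begin{cases}C\frac r\kappa(1+r\dist(x,y))^{-d-1},&r\le\kappa,\\ CW_x(y)^{-d},&r\ge\kappa .\end{cases}
\]
Integration in $y$ proves the fourth bound. For the third we use \eqref{vac} and \eqref{Z}. The latter bounds $\|[A,Z_y]\|_1$ by $C\sigma_y/\eta$ if $r\le\kappa$, and by $C\sqrt{nr^{-d}}\,W_x(y)^{-d}$ if $r\ge\kappa$.

\emph{Step 3: moments.} For every $j$,
\begin{equation}\label{mom}
\|\widetilde A_1\cdots\widetilde A_j\psi_t\|\le C_j\prod_i|A_i|_* .
\end{equation}
To see this, let $Y_j(t)$ be the supremum of the left hand side over $|A_i|_*\le1$, and let $Y_0=1$. It is finite, and $Y_j(0)\le C_j$ by \eqref{onebody}. Differentiating $e^{-t\cG}\widetilde A_1\cdots\widetilde A_j\psi_t$ replaces one factor by
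\begin{equation}\label{comm}
[\widetilde A_i,\cG]=\sum\pm\tfrac12\kappa^d\int\Big(\dG([A_i,Z_y])\widetilde Z'_y+\widetilde Z_y\,\dG([A_i,Z_y'])\Big)dy .
\end{equation}
Commute the factor $\dG([A_i,Z_y])$ to the far left. This produces only second quantizations of nested commutators, whose trace norms are at most $C\|[A_i,Z_y]\|_1$. Since $\|\dG(A)\|\le\|A\|_1$, we get $Y_j(t)\le C_j+C_j\int_0^t\sum_{i\le j}Y_i$. Gronwall's inequality proves \eqref{mom}.

\emph{Step 4: linearization.} In \eqref{comm}, replace each $\dG([A,Z_y])$ by its expectation in $\psi_0$. Call the resulting error $\mathcal R(\widetilde A)$. By \eqref{mom}, $\|\mathcal R(\widetilde A)\psi_t\|\le C|A|_{**}$. In momentum space,
\[
[b_k(f),\cG]=b^*_{-k}(M_kf)+\mathcal R(b_k(f)),\qquad[\rho_k,\cG]=b_k(M_k1)+b_{-k}^*(M_k1)+\mathcal R(\rho_k),
\]
and the adjoint relation holds for $b_k^*(f)$. Parseval's identity in $x$ and \eqref{norms} give, for each symbol $f$,
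\[
\sum_{k\in\kappa\mathcal D}\|\mathcal R(b_k(f))\psi_t\|^2\le C\kappa^{2d},\qquad\sum_{r\le|k|<2r}\|\mathcal R(\rho_k)\psi_t\|^2\le Cr^2\bar r^{2d-2}.
\]
The first bound also holds for $b_k^*(f)$. For each $k$ these equations form a finite linear system with bounded coefficients, and $M_k=0$ outside $\kappa\mathcal D$. Duhamel's formula gives
\begin{align*}
e^{-t\cG}b_k(f)\psi_t&\simeq b^*_{-k}(\sinh(tM_k)f)\psi_0,\\
e^{-t\cG}b^*_{-k}(f)\psi_t&\simeq b^*_{-k}(\cosh(tM_k)f)\psi_0,\\
e^{-\cG}\rho_k\psi_1&\simeq b^*_{-k}(e^{M_k}1)\psi_0,
\end{align*}
where the errors obey the same square-summed bounds.

The function $\ve f_a/(k_F\kappa)$ is a sum of two symbols, and $\|b^*_{-k}(u)\psi_0\|=\|u\|$. Therefore
\begin{align*}
\frac d{dt}\langle\psi_t,T\psi_t\rangle&=\frac2n\mathrm{Re}\sum m_{aa'}(k/\kappa)\langle b_k(\ve f_a)\psi_t,b_{-k}^*(f_{a'})\psi_t\rangle\\
&=\frac d{dt}\sum_k\tr(\ve\sinh^2tM_k)+O(\eta k_F\kappa^{d+1}).
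\end{align*}
For $K\le r\le CK'$, the error $Cr^{2d}$ in $\rho_k$ is $o(k_F^{d-1}r^{d+1})$ uniformly in $r$. Hence
\begin{equation}\label{bogenergy}
\langle\psi_1,T\psi_1\rangle+\frac12\sum_{\Lambda(K')\setminus\Lambda(K)}w_k\|\rho_k\psi_1\|^2\le\sum_{k\notin\Lambda(K)}\mathcal F_k+o(k_F\kappa^{d+1}),
\end{equation}
where $\mathcal F_k=w_kn_k/2$ outside $\kappa\mathcal D$.

The state $\psi_1$ is admissible. It contains no momenta above $2k_F$, which gives (A1). The sum in (A2) is at most $2\sum_{\Lambda(K)}n_k|k|^{-2}+C\kappa^{2d-2}\log\kappa$, and the last term is $o((k_FK)^{d-1})$. Finally, \eqref{crit} follows from \eqref{norms} and \eqref{mom}.

Insert \eqref{bogenergy}, \eqref{opt} and \eqref{tails} into Proposition \ref{feedback}. Let $N\to\infty$, then $\delta\to0$, then $\gamma\to0$.
\end{proof}

\subsection{Conclusion}

In the next two proofs $w=N^{-\alpha}\widehat v$ and $g=N^{1-\alpha}/k_F^2\to\infty$. Thus $N^{(1-\alpha)/2}=k_F\sqrt g$.

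\begin{proof}[Proof of Theorem \ref{main}]
The lower bound is Lemma \ref{sumrule}. For the upper bound we may assume $\Sigma<\infty$. Use \eqref{U0} with $s=2d+2$, $\kappa=g^{1/s}$ and $K=\delta\kappa$. The condition $K\le k_F^{1-c}$ holds for some $c>0$ because $\alpha>-1-\frac4d$. For $k\notin\Lambda(K)$ we have $w_kn_k\le C\sqrt{g_k}\,\omega_k\le C_\delta\omega_k$. So the second sum in \eqref{U0} is $o(k_F\sqrt g)$. The upper limit in \eqref{plasmon} is therefore at most $(1+\gamma)\Sigma+C_\gamma\delta^{d+1}$. Let $\delta\to0$ and then $\gamma\to0$.

Now let $v=2a\cos(2\pi x^1)$, so that $\Sigma=2\pi\sqrt{2a}$. The interaction is $\lambda|z|^2$, where $\lambda=aN^{-\alpha}$ and $z=\sum_je^{2\pi ix_j^1}$. Fix a small $\tau>0$. Consider the four slabs in which $2\pi x^1$ is within $\tau^2$ of $\frac\pi6$, $-\frac\pi6$, $\frac{5\pi}6$ and $-\frac{5\pi}6$. In each slab put $N/4+O(1)$ normalized orbitals, supported in disjoint cubes of side $c_\tau N^{-1/d}$. Their kinetic energy is at most $C_\tau N^{1+2/d}$. Let $\Phi_t$ be their Slater determinant after translating the first two slabs by angles $t=(t_1,t_2)\in[-\tau,\tau]^2$.

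For each fixed configuration in the support of $\Phi_0$, the translated configuration has
\[
z=\tfrac N4\big(ie^{i\pi/6}t_1+ie^{-i\pi/6}t_2+O(\tau^2)\big).
\]
The derivative in $t$ equals that of the linear part up to $O(\tau N)$. So $t\mapsto z$ is injective, its Jacobian is constant up to a factor $1+O(\tau)$, and its image contains the disc $|z|\le c\tau N$. Also, the Gram matrix of $\nabla\,\mathrm{Re}\,z$ and $\nabla\,\mathrm{Im}\,z$ is $\pi^2N(\mathrm{diag}(1,3)+O(\tau))$. Let
\[
\Theta=\exp\Big(-\frac{(\mathrm{Re}\,z)^2}{4\sigma_1^2}-\frac{(\mathrm{Im}\,z)^2}{4\sigma_2^2}\Big),\qquad(\sigma_1^2,\sigma_2^2)=\frac\pi2\sqrt{\frac N\lambda}\,(1,\sqrt3).
\]
As trial state take the normalized mixture of the functions $\Theta\Phi_t$ with weight $dt$. Use $|\nabla(\Theta\Phi_t)|^2\le(1+\tau)|\Phi_t\nabla\Theta|^2+2\tau^{-1}|\Theta\nabla\Phi_t|^2$, and integrate first over $t$ by changing variables to $z$. The integrals are Gaussian, and we obtain
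\[
E_N-E_N^{(0)}\le(1+O(\tau))\,\pi(1+\sqrt3)\sqrt{\lambda N}+C_\tau N^{1+2/d}.
\]
For $\alpha\le-1-\frac4d$ we have $N^{1+2/d}\le N^{(1-\alpha)/2}$. Since $1+\sqrt3<2\sqrt2$, this contradicts \eqref{plasmon} when $\tau$ is small and $a$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{power}]
Put $\kappa=(ag)^{1/s}$. Then $g_k\le C(\kappa/|k|)^s$.

Let $s<2d+2$ and $\alpha>\alpha_s$. Then $\kappa\le k_F^{1-c}$ for some $c>0$, and Proposition \ref{bog} applies with $G(q)=|q|^{-s}$.

Let $s>2d+2$ and $\alpha>\alpha_s$. By \eqref{I} and dominated convergence, $\cE(w)\sim\Sigma k_F\sqrt g$. Lemma \ref{sumrule} gives the lower bound. For the upper bound use \eqref{U0} with $K=\min\{\kappa,k_F^{1-c}\}$. The condition $\alpha>\alpha_s$ says that $\kappa^{s/2}$ is smaller than $k_F^{s-d-1}$ by a power of $N$. For small $c$, both $K^{d+1}$ and $\kappa^sK^{d+1-s}$ are therefore $o(\kappa^{s/2})$.

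Let $\alpha\le\alpha_s$. Using \eqref{U0} with $K=k_F^{1-c}$ gives
\[
E(w)\le Ck_F\kappa^sK^{d+1-s}\le N^{2-\alpha-s/d+Cc}
\]
for every small $c>0$. For the lower bound we use a standard argument \cite{M94}. Let $F\ge0$ be the Fej\'er kernel with frequencies $|k|_\infty\le r$. Then
\[
N^2+\sum_{\Lambda(r)}|\rho_k|^2\ge\sum_{i,j}F(x_i-x_j)\ge cNr^d .
\]
Taking $r$ to be a large multiple of $k_F$ gives $E(w)\ge cN^{2-\alpha}k_F^{-s}$. Finally, \eqref{I} gives $\cE(w)\le Ck_F\kappa^{\max\{d+1,s/2\}}$, which is smaller by a power of $N$ if $\alpha<\alpha_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TL}]
Put $\lambda=\rho^{-\alpha}$. Consider first $N$ particles, filling a Fermi ball, on a torus of side $L$ with the periodized interaction $\lambda V_L$. Suppose $N/L^d=\rho(1+O(L^{-c}))$. By scaling, the ground state energy is
\[
L^d\big(e^{(0)}+O(\rho^CL^{-c})\big)+L^{-2}E(w),\qquad w_k=\lambda L^{2-d}\widehat V(k/L).
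\]
We claim that, as $\rho,L\to\infty$,
\begin{equation}\label{per}
E(w)\ge(1-o(1))L^{d+2}e_{\rm RPA},
\end{equation}
and that the opposite inequality, with $1+o(1)$, holds if $L$ is bounded by a power of $\rho$.

In case (b) this is Proposition \ref{bog} with $\kappa=L$, after decreasing $s$ if necessary. In case (a) restrict $w$ to $\delta L<|k|<L/\delta$. Then $\cE(w)\le C\rho^{(1-\alpha)/2}L^{d+2}=o(NL^2)$, since $\alpha>-1$. So Theorem \ref{lower} and \eqref{I} give \eqref{per}. The upper bound follows from \eqref{U0} as in Theorem \ref{main}, with exponent $2d+2$, $\kappa=L(\lambda\rho/k_\rho^2)^{1/(2d+2)}$ and $K=\delta\kappa$.

It remains to change the boundary conditions. Let $R=L^{(2d+1)/(2d+2)}$, so that $L^dR^{-d-1}=L^{-1/2}$. A Dirichlet state in a cube of side $L-R$ is also a state on the torus. On its support, replacing $V$ by $V_L$ changes the energy by $O(\lambda N^2R^{-d-1})$. Let $L\to\infty$ at fixed $\rho$, with $N=\rho(L-R)^d$. Then \eqref{per} gives the lower bound on $e(\rho)$.

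For the upper bound take $N\sim\rho^A$ with $A$ large, and define $L$ by $N=\rho(L+3R)^d$. Average the periodic trial state over translations. Following \cite{R71}, choose $\chi$ supported in $[-R,L+R]^d$ and equal to $1$ on $[R,L-R]^d$, with
\[
\sum_{j\in\Z^d}\chi^2(x+Lj)=1,\qquad|\nabla\chi|\le C/R .
\]
Extend the wave functions periodically and multiply them by $\prod_i\chi(x_i)$. This preserves the norm and adds at most $CN/R^2$ to the kinetic energy.

If the first particle of a pair is at distance at least $2R$ from the boundary of $[0,L]^d$, their interaction changes by at most $C\lambda R^{-d-1}$. Otherwise it changes by at most $C\lambda(1+\dist(x_i,x_j))^{-d-1}$, where the distance is taken on the torus. By translation invariance and the pair bound in Proposition \ref{feedback}, the pairs of the second kind contribute at most $C\lambda\rho^2L^{d-1}R$.

Now place copies of this Dirichlet state on the lattice $(L+3R)\Z^d$. The resulting state has density $\rho$. The interaction between different copies is at most $C\lambda N^2R^{-d-1}$ per copy. All these errors are $O(\rho^CL^{-c})$ per volume, with $c$ and the exponent $C$ independent of $A$. They are $o(e_{\rm RPA})$ if $A$ is large.
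\end{proof}

\end{document}
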